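\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\title{The growth of Bernstein type constants in Ornstein non-inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_N$ be the best constant in $\|D^\beta f\|_1\le K_N\sum_j\|D^{\alpha_j}f\|_1$ for trigonometric polynomials of degree at most $N$. Under geometric conditions on the multi-indices, Kazaniecki and Wojciechowski proved that $K_N\ge c(\ln N)^\phi$, and they conjectured that the optimal exponent is $1$. We double the exponent in their main theorem and show that the new exponent is sharp in general, so the conjecture is false. We find the optimal exponent whenever the $D^{\alpha_j}$ are pure derivatives. For the mixed second derivative, $K_N\asymp\ln N/\ln\ln N$. Without geometric conditions $K_N$ always tends to infinity, but it can be $O((\ln\ln N)^5)$.
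\end{abstract}

\section*{Introduction}

Ornstein \cite{O} discovered that homogeneous differential operators of a common order satisfy no non-trivial estimates in $L_1$. In particular, let $\alpha_1,\dots,\alpha_m$ and $\beta\notin\{\alpha_j\}$ be multi-indices of the same order, and let $K_N$ be the smallest constant such that
\begin{equation}\label{main}
\|D^\beta f\|_1\le K_N\sum_{j=1}^m\|D^{\alpha_j}f\|_1
\end{equation}
for all $f$ on $\T^d$ with spectrum in $[-N,N]^d$. Then $K_N\to\infty$. (The Haar measure is normalized.)

The rate of growth was first studied by Kazaniecki and Wojciechowski \cite{KW}. Using Riesz products they proved, for two classes of multi-indices, that $K_N\gtrsim(\ln N)^\phi$ with some $\phi\le1/2$. They conjectured that the right exponent is $1$. We improve these bounds and prove upper bounds of smaller order than $\ln N$. Three examples show what can happen.

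\begin{Cor}\label{examples}
Let $d=2$.
\begin{enumerate}
\item For $\partial_1\partial_2$ against $\partial_1^2,\partial_2^2$ we have $K_N\asymp\ln N/\ln\ln N$.
\item For $\partial_1^2\partial_2$ against $\partial_1^3,\partial_2^3$ we have $K_N\asymp(\ln N)^{2/3}$.
\item For $\partial_1^3\partial_2^3$ against the other derivatives of order six, $K_N\lesssim(\ln\ln N)^5$.
\end{enumerate}
\end{Cor}

The exponents obtained in \cite{KW} for the first two examples are $1/2$ and $1/3$. The conjectured exponent is thus correct in the first example, although the order $\ln N$ is not attained, and it is incorrect in the second. By the third example, no bound $(\ln N)^\phi$ with $\phi>0$ holds without a geometric hypothesis.

Our lower bounds use the Riesz products of \cite{KW}, with much smaller gaps between the frequencies. The same products appear on quantum tori in \cite{TW}. Qualitative proofs of Ornstein's theorem by rank-one convexity are in \cite{CFM,KK,KSW}, and the related blow-up of $L_p$ constants as $p\to1$ is studied in \cite{Ca}.

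Our upper bounds are quantitative relatives of the rank-one theorems of Alberti \cite{A} and of De Philippis and Rindler \cite{DR}. They measure how far a vector field is from having a constant direction by the loss of its $L_1$ norm under smoothing. This device is taken from the work of Ayoush, Stolyarov and Wojciechowski, see \cite{ASW,S}.

\section*{Results}

As in \cite{KW}, we allow anisotropic homogeneity. We assume throughout that $d\ge2$ and that for some $\Lambda=(\lambda_1,\dots,\lambda_d)\in\N^d$, where $\N=\{1,2,\dots\}$,
\[
\langle\beta,\Lambda\rangle=\langle\alpha_1,\Lambda\rangle=\dots=\langle\alpha_m,\Lambda\rangle=\ell>0 .
\]
The case $\Lambda=(1,\dots,1)$ is called isotropic. All estimates are for large $N$, with constants independent of $N$.

\begin{Thm}\label{lower}
{\rm(a)} Suppose that $|\alpha_1|\equiv\dots\equiv|\alpha_s|\pmod 2$, where $1\le s<m$, and that for some $\Gamma\in\N^d$
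\[
\langle\alpha_1,\Gamma\rangle=\dots=\langle\alpha_s,\Gamma\rangle>\langle\beta,\Gamma\rangle>\langle\alpha_{s+1},\Gamma\rangle\ge\dots\ge\langle\alpha_m,\Gamma\rangle .
\]
Put $\theta=\langle\alpha_1-\beta,\Gamma\rangle/\langle\alpha_1-\alpha_{s+1},\Gamma\rangle$. Then $K_N\gtrsim(\ln N/\ln\ln N)^{1-\theta}$. If $s=1$, then
\[
K_N\gtrsim(\ln N)^{1-\theta}.
\]
{\rm(b)} Suppose that all $|\alpha_j|$ have the same parity, and that for some $\varepsilon\in\{0,1\}^d$ all the numbers $\langle\alpha_j-\beta,\varepsilon\rangle$ are odd. Then $K_N\gtrsim\ln N/\ln\ln N$.
\end{Thm}

The case $s=1$ is the setting of the first theorem of \cite{KW}, where the exponent is $(1-\theta)/2$. Part (b) corresponds to the second theorem there, where the exponent is $1/2$. Our next result shows that both new bounds can be attained.

\begin{Thm}\label{pure}
Let $D^{\alpha_j}=\partial_j^{k_j}$ for $j=1,\dots,d$, and let $\beta\in\N^d$. Put $\theta_j=\beta_j/k_j$, so that $\sum\theta_j=1$.

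{\rm(i)} If all $k_j$ are even and some $\beta_j$ is odd, then $\ln N/\ln\ln N\lesssim K_N\lesssim\ln N$. In the isotropic case $K_N\asymp\ln N/\ln\ln N$.

{\rm(ii)} In all other cases put
\[
\phi=\begin{cases}1-\min_j\theta_j&\text{if all $k_j$ have the same parity,}\\[2pt]
\max\big(\sum_{k_j\ \mathrm{even}}\theta_j,\ \sum_{k_j\ \mathrm{odd}}\theta_j\big)&\text{otherwise.}\end{cases}
\]
Then $(\ln N/\ln\ln N)^\phi\lesssim K_N\lesssim(\ln N)^\phi$, with an additional factor $\ln\ln N$ on the right if $\phi=1/2$. In the isotropic case, and also for $d=2$, we have $K_N\gtrsim(\ln N)^\phi$.
\end{Thm}

\begin{Rem}
A variable with $\beta_j=0$ can be deleted by Fubini's theorem, so the assumption $\beta\in\N^d$ is harmless. The assumption on $|\alpha_j|$ in Theorem \ref{lower}(b) is not made in \cite{KW}. It is automatic in the isotropic case and for $d=2$, but our bound fails without it: $k=(6,6,3)$ and $\beta=(1,1,2)$ admit $\varepsilon=(1,0,0)$, while $\phi=2/3$.
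\end{Rem}

In the plane we can say exactly when the conjectured exponent is right.

\begin{Cor}\label{plane}
Let $d=2$, and let $\beta\notin\{\alpha_j\}$ lie in the convex hull of the $\alpha_j$. If $\alpha_j-\beta\in2\mathbb Z^2$ for some $j$, then $K_N\lesssim(\ln N)^\phi$ for some $\phi<1$. Otherwise the conclusions of Theorem \ref{pure}{\rm(i)} hold.
\end{Cor}

The last two theorems concern the situation without geometric hypotheses.

\begin{Thm}\label{slow}
Let $\tau$ be a real even function on $\R^2$, smooth off the origin and homogeneous of degree two. For every trigonometric polynomial $u$ of degree at most $N$,
\[
\|\tau(D)u\|_1\lesssim(\ln\ln N)^5\,\|\nabla^2u\|_1 .
\]
\end{Thm}

\begin{Thm}\label{qual}
Let $Q,P_1,\dots,P_m$ be complex linear combinations of the $D^\alpha$ with $\langle\alpha,\Lambda\rangle=\ell$. Suppose that $\|Qf\|_1\le C\sum_j\|P_jf\|_1$ for all trigonometric polynomials $f$, or for all $f\in C_0^\infty(\R^d)$. Then $Q\in\operatorname{span}\{P_j\}$. In particular, $K_N\to\infty$ whenever $\beta\notin\{\alpha_j\}$.
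\end{Thm}

This is Conjecture 1 of Kazaniecki, Stolyarov and Wojciechowski \cite{KSW}, who proved it when all the orders $|\alpha|$ that occur have the same parity.

The first two items of Corollary \ref{examples} are cases of Theorem \ref{pure}. For the third, write
\[
\xi_1^3\xi_2^3=\frac{\xi_1^7\xi_2^3}{\xi_1^8+\xi_2^8}\,\xi_1^4+\frac{\xi_1^3\xi_2^7}{\xi_1^8+\xi_2^8}\,\xi_2^4
\]
and apply Theorem \ref{slow} to $\partial_1^4f$ and $\partial_2^4f$.

\section*{Proof of Theorem \ref{lower}}

Let $n$ be large. In part (a) put $\zeta_j=2^{\gamma_j}$, where $\Gamma=(\gamma_j)$, and $R=\lceil n^{1/\langle\alpha_1-\alpha_{s+1},\Gamma\rangle}\rceil$. In part (b) put $\zeta_j=(-1)^{\varepsilon_j}$, $s=m$, $\Gamma=0$, $R=1$ and $\theta=0$. In both parts $\zeta^{\alpha_j-\alpha_1}=1$ for $j\le s$, and $\zeta^{\beta-\alpha_1}\ne1$. For a large integer $M$ define $a_k\in\mathbb Z^d$ and the Riesz products $\psi_k$ by
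\[
a_k(j)=M^{k\lambda_j}R^{\gamma_j}\zeta_j^{\,k\bmod2},\qquad
\psi_k(x)=\prod_{1\le l<k}(1+\cos\langle a_l,x\rangle).
\]
Then $\psi_k\ge0$, $\int\psi_k=1$, and the spectrum of $\psi_k$ lies in the box $|\xi_j|\le C|a_k(j)|/M$.

We need a variant of Lata\l a's inequality \cite{L,BLNT} that allows sines and a fixed $M$.

\begin{Lem}\label{riesz}
Let $(c_k)$ be a fixed $2$-periodic complex sequence with $c_1\ne c_2$. Put $u_k(t)=\operatorname{Re}(c_ke^{it})$ and $S_k=\sum_{l<k}\psi_lu_l(\langle a_l,x\rangle)$. There are $c>0$ and $M_0$ such that $\|S_{2n+1}\|_1\ge cn-1$ for all $n$ and all $M\ge M_0$.
\end{Lem}

\begin{proof}
Let $G_k=(S_k,\psi_k)$. Bernstein's inequality, applied to each summand, gives $\|\partial_1G_k\|_1\lesssim\sum_{l<k}|a_l(1)|\lesssim|a_k(1)|/M$. For a Lipschitz function $\Phi$ on $\R^2$ let $T_k\Phi(S,\psi)$ be the mean over $t\in\T$ of $\Phi(S+\psi u_k(t),\psi(1+\cos t))$. Averaging over translations of $x_1$ by at most $2\pi/|a_k(1)|$, we obtain
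\begin{equation}\label{transfer}
\int\Phi(G_{k+1})=\int(T_k\Phi)(G_k)+O(\operatorname{Lip}\Phi/M).
\end{equation}

Let $\Phi$ be the Euclidean norm and let $k$ be odd. Then $T_kT_{k+1}\Phi(z,1)$ is the mean over $\T^2$ of $\Phi(z+U,1+V)$, where
\[
U=u_1(t_1)+(1+\cos t_1)u_2(t_2),\qquad V=\cos t_1+(1+\cos t_1)\cos t_2 .
\]
The identity $U=zV$ would force $c_1=c_2=z$. Hence Jensen's inequality is strict for every real $z$. By continuity and homogeneity, for every $Z$ there is $c_Z>0$ such that
\[
T_kT_{k+1}\Phi(S,\psi)\ge\Phi(S,\psi)+c_Z\,\psi\,\mathbf 1_{\{|S|\le Z\psi\}}\qquad(\psi\ge0).
\]
We have $\sqrt{1+y}\le1+y/2-y^2/16$ on $[-1,1]$. By lacunarity, $\int\sqrt{\psi_k\psi_l}\le(31/32)^{k-l}$ for $l<k$, and so $\int\sqrt{\psi_k|S_k|}\lesssim1$. Thus $\int_{\{|S_k|>Z\psi_k\}}\psi_k\le1/2$ for a fixed large $Z$. Two applications of \eqref{transfer} now give $\|G_{k+2}\|_1\ge\|G_k\|_1+c_Z/2-C/M$. We sum over odd $k$.
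\end{proof}

Define $f$, with the same spectrum as the right-hand side, by
\[
D^{\alpha_1}f=\psi_{2n+1}-1=\sum_{k=1}^{2n}\psi_k\cos\langle a_k,x\rangle .
\]
For $\mu\in\{\beta,\alpha_2,\dots,\alpha_m\}$ let $m_\mu(\xi)=(i\xi)^{\mu-\alpha_1}$. Consider $m_\mu(\xi)/m_\mu(a_k)-1$ in the variables $M(\xi_j/a_k(j)-1)$. On any fixed cube it is $O(1/M)$ together with all its derivatives. After a smooth cutoff it is therefore an $L_1$ multiplier of norm $O(1/M)$. Hence
\[
D^\mu f=\sum_{k=1}^{2n}\psi_k\operatorname{Re}\big(m_\mu(a_k)e^{i\langle a_k,x\rangle}\big)+O_{L_1}\big(nR^{\langle\mu-\alpha_1,\Gamma\rangle}/M\big),
\]
where $m_\mu(a_k)=i^{|\mu|-|\alpha_1|}R^{\langle\mu-\alpha_1,\Gamma\rangle}(\zeta^{\mu-\alpha_1})^{k\bmod2}$.

For $j>s$ this gives $\|D^{\alpha_j}f\|_1\lesssim1$, by the choice of $R$. For $2\le j\le s$ the main term is $\pm D^{\alpha_1}f$, so $\|D^{\alpha_j}f\|_1\le2+Cn/M$. Also $\|D^{\alpha_1}f\|_1\le2$. Lemma \ref{riesz} gives $\|D^\beta f\|_1\gtrsim n^{1-\theta}$ once $M$ exceeds a constant. Finally, $\ln\deg f\lesssim n\ln M$. We take $M$ to be a large constant if $s=1$, and $M=n$ otherwise. \qed

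\section*{Proof of Theorem \ref{pure}}

\subsection*{Lower bounds}

In (i) we apply Theorem \ref{lower}(b). In (ii) let $E$ be a non-empty proper set of indices on which $k_j$ has constant parity. Put $\gamma_j=2\lambda_j$ for $j\in E$ and $\gamma_j=\lambda_j$ otherwise. Theorem \ref{lower}(a) applies with $s=\#E$ and $1-\theta=\sum_{j\in E}\theta_j$, and the best choice of $E$ gives $\phi$. For $d=2$ we have $s=1$. The isotropic case reduces to $d=2$ by taking functions of the two variables $x_i$ and $\sum_{j\ne i}x_j$, where $\theta_i$ is minimal.

\subsection*{Tools for the upper bounds}

Put $\delta_tx=(t^{\lambda_j}x_j)_j$, $|x|_\Lambda=\sum|x_j|^{1/\lambda_j}$ and $|\Lambda|=\sum\lambda_j$. A \emph{symbol} is a smooth function on $\R^d\setminus\{0\}$ invariant under all $\delta_t$. Symbols depending on parameters will always have uniformly bounded derivatives on the unit sphere. Let
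\[
\omega(\xi)=\int_0^\infty\big(1-e^{-|\delta_s\xi|^2}\big)\frac{ds}{s^2}.
\]
This function is positive and smooth off the origin, and $\omega(\delta_t\xi)=t\omega(\xi)$. By the L\'evy--Khintchine formula, $e^{-t\omega}$ is the Fourier transform of an even probability density $p_t$. In the isotropic case this is a Poisson kernel. Write $H_tg=p_t*g$. For every symbol $\mu$,
\begin{equation}\label{kernel}
p_t(x)\asymp t^{-|\Lambda|}(1+|x|_\Lambda/t)^{-|\Lambda|-1},\qquad|(\mu\,t\omega\,e^{-t\omega})^\vee|\lesssim p_t .
\end{equation}
It suffices to check this for $t=1$. The upper bounds follow by dyadic decomposition, since on the shell $|\xi|_\Lambda\asymp2^{-i}$, $i\ge0$, the functions $1-e^{-\omega}$ and $\mu\omega e^{-\omega}$ are $O(2^{-i})$ with all rescaled derivatives. For the lower bound, the range $s\ge1$ defines a compound Poisson factor of $p_1$. Its one-jump term is $e^{-1}\int_1^\infty(e^{-|\delta_s\cdot|^2})^\vee s^{-2}ds\gtrsim(1+|x|_\Lambda)^{-|\Lambda|-1}$, and such a bound survives convolution with a fixed probability measure.

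For a multiplier $a$ put $\|a\|_{(t)}=\int(1+|z|_\Lambda/t)^{|\Lambda|+1}\,d|\check a|(z)$. This norm is submultiplicative, and by \eqref{kernel}
\begin{equation}\label{weight}
|\check a|*p_t\lesssim\|a\|_{(t)}\,p_t .
\end{equation}
A symbol cut off smoothly to $L$ dyadic shells in $\{|\xi|_\Lambda\gtrsim1/t\}$ has $\|\cdot\|_{(t)}\lesssim L$. We fix a smooth $\chi$ equal to $1$ for $|\xi|_\Lambda\le1/2$ and to $0$ for $|\xi|_\Lambda\ge1$.

We work with real trigonometric polynomials of mean zero on arbitrary rectangular tori, with spectrum in $\{1\le|\xi|_\Lambda\le2^n\}$. For such $g$, any symbol $\mu$ and $t\le2^{-n}$, summation over dyadic shells gives
\begin{equation}\label{trivial}
\|\mu(D)g\|_1\lesssim n\|g\|_1,\qquad\|\mu(D)(g-H_tg)\|_1+\|\mu(D)H_1g\|_1\lesssim\|g\|_1 .
\end{equation}
If $g\not\equiv0$, then $H_tg\ne0$ almost everywhere, by analyticity.

For vectors $G$ and $e\ne0$, let $G^\perp$ be the component of $G$ orthogonal to $e$, and let $b(G,e)=|G|-G\cdot e/|e|$. Then
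\begin{equation}\label{perp}
|G^\perp|^2\le2|G|\,b(G,e).
\end{equation}
If $G$ is random with mean $e$, then $\E b(G,e)=\E|G|-|e|$, and hence
\begin{equation}\label{perp2}
(\E|G^\perp|)^2\le2\,\E|G|\,(\E|G|-|e|).
\end{equation}

\subsection*{Reduction to a cone}

We may assume that $f$ is real and has mean zero. Put $P_j(\xi)=(i\xi_j)^{k_j}$ and $g_j=\partial_j^{k_j}f$, and normalize so that $\sum\|g_j\|_1=1$. Choose $\eta\in C_0^\infty(0,\infty)$ with $\sum_{i\in\mathbb Z}\eta(2^ir)=1$. For integer vectors $l$ with $\min l_j=0$ let
\[
\eta_l=\prod_{j\ge2}\eta\big(2^{l_j-l_1}|P_j/P_1|\big),\qquad\tau=(i\xi)^\beta\eta_0 .
\]
Then $D^\beta f=\sum_l\eta_l(D)D^\beta f$, and only those $l$ with $\max l_j\lesssim\ln N$ contribute. The substitution $\xi_j'=2^{l_j/k_j}\xi_j$ turns the term with index $l$ into $2^{-\sum\theta_jl_j}\tau(D')f$, and it multiplies $g_j$ by $2^{l_j}$. The new spectrum satisfies our convention with $n\asymp\ln N$.

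On the support of $\tau$ all the $|P_j|$ are comparable, so every $\tau/P_j$ is a symbol. By \eqref{trivial}, $\|\tau(D)f\|_1\lesssim n\min_j\|g_j\|_1$. Summing over $l$ already gives $K_N\lesssim\ln N$. The following lemma improves on this.

\begin{Lem}\label{cone}
Let $I\subset\{1,\dots,d\}$ and $R\ge1$. Suppose that $\min_{j\in I}\|g_j\|_1\le1$ and $\max_{j\in I}\|g_j\|_1\le R$.

{\rm(a)} In case {\rm(ii)}, let $I=\{1,\dots,d\}$ if all $k_j$ have the same parity. Otherwise let $I$ be a pair of indices whose $k_j$ have opposite parity. Then $\|\tau(D)f\|_1\lesssim\sqrt{nR}$.

{\rm(b)} In the isotropic case of {\rm(i)}, let $I=\{1,\dots,d\}$. Then $\|\tau(D)f\|_1\lesssim n/\ln n+Rn^{3/4}$.
\end{Lem}

The lemma implies the theorem. In (i) we use (b) for the terms with $2^{\max l_j}\le n^{1/8}$, and the bound $O(n)$ for the others. The total is $O(n/\ln n)$. In (ii) put
\[
\Sigma(\vartheta)=\sum_{r\ge0}2^{-\vartheta r}\min\big(n,\sqrt{n2^r}\big).
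\]
This is $O(n^{1-\vartheta})$, $O(\sqrt n\ln n)$ or $O(\sqrt n)$ according as $\vartheta<1/2$, $\vartheta=1/2$ or $\vartheta>1/2$. For equal parities we take $R=2^{\max l_j}$ and obtain $K_N\lesssim\sum_j\Sigma(\theta_j)$. For mixed parities, let $E$ be a parity class whose complement contains an index $i$ with $l_i=0$. We pair $i$ with the $j\in E$ for which $l_j$ is smallest. The sum over such $l$ is $O(\Sigma(\sum_{j\in E}\theta_j))$. Both estimates give the stated bound.

To prove the lemma, write $g=(g_j)_{j\in I}$ and $P=(P_j)_{j\in I}$, and relabel so that $1\in I$ and $\|g_1\|_1\le1$.

\subsection*{Case I: proof of Lemma \ref{cone}(a)}

We may assume that $R\le n$. Suppose first that the parities are equal. Then $P=\kappa\tilde P$ with $\kappa\in\{1,i\}$ and $\tilde P$ real. Moreover, $\tau/P_1$ is a smooth compactly supported function $\varphi$ of the real ratios $P_j/P_1$. Indeed, $|\xi^\beta/P_1|=\prod_j|P_j/P_1|^{\theta_j}$, so only the sign needs checking. If the $k_j$ are even, so are the $\beta_j$. If the $k_j$ are odd, then $\sum\theta_j=1$ forces $|\beta|$ to be odd, and the sign of $\xi^\beta/\xi_1^{k_1}$ is $\prod_j\operatorname{sgn}(\xi_j\xi_1)^{\beta_j}$. Put $F(G)=G_1\varphi(G_2/G_1,\dots,G_d/G_1)$. For mixed parities put $F=0$.

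In both cases $F$ is smooth off the origin, and $|F(G)|\lesssim|G_1|$. For real $e\ne0$ and a large constant $C_0$ there are symbols $\nu_e,\mu_e$ such that
\begin{equation}\label{divide}
\tau-\nabla F(e)\cdot P=\begin{cases}\mu_e\,(P_1-\frac{e_1}{e_j}P_j)&\text{if }|e_j|=\max_i|e_i|>C_0|e_1|,\\ \nu_e\cdot P^\perp&\text{if }\max_i|e_i|\le C_0|e_1|.\end{cases}
\end{equation}
In the first line $\nabla F(e)=0$, and the bracket is comparable to $|P_1|$ on $\operatorname{supp}\tau$. For mixed parities the second line holds because the ratio of the two components of $P$ is imaginary, so that $|P^\perp|\asymp|P|$ on $\operatorname{supp}\tau$. For equal parities the left side is $\kappa(F(G)-\nabla F(e)\cdot G)$ at $G=\tilde P$. This function of $G$ vanishes on the line $\R e$, and we divide it by $G^\perp$ using Hadamard's lemma on the unit sphere.

Fix $x$ and $t$. Let $G=H_{t/2}g(x-z)$, where $z$ is random with density $p_{t/2}$. Then $e=\E G=H_tg(x)$. Let $A$ run over the identity and the maps $A_{j,\sigma}G=(G_1,G_j/\sigma)$, where $j\in I\setminus\{1\}$ and $\sigma\in[1,R]$ is a power of two. Put
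\[
B_t(x)=\sum_A\big(\E|AG|-|Ae|\big),\qquad w_t(x)=|e_1|+|e|/R .
\]
Then $\|w_t\|_1\lesssim1$ and $\|B_t\|_1=\sum_A(\|AH_{t/2}g\|_1-\|AH_tg\|_1)$. By telescoping,
\[
\int_0^\infty\|B_t\|_1\frac{dt}t\lesssim\sum_A\|Ag\|_1\lesssim R .
\]

Let $\Theta_t=H_t\tau(D)f-F(H_tg)$. By \eqref{divide} and \eqref{kernel}, $t|\partial_t\Theta_t(x)|$ is at most a constant times $\E|G_1-\frac{e_1}{e_j}G_j|$ or $\E|G^\perp|$, according to the line of \eqref{divide}. In the first case take $A=A_{j,\sigma}$ with $\sigma\asymp\min(|e_j/e_1|,R)$. In the second take the identity. Either way, the quantity under $\E$ is comparable to the length of the component of $AG$ orthogonal to $Ae$, and $|Ae|\lesssim w_t$. So \eqref{perp2} gives
\[
t|\partial_t\Theta_t|\lesssim\sqrt{B_tw_t}+B_t .
\]
We integrate in $x$ and over $2^{-n}\le t\le1$. By \eqref{trivial}, the bound $|F(G)|\lesssim|G_1|$ and the Cauchy--Schwarz inequality, $\|\tau(D)f\|_1\lesssim1+\sqrt{nR}+R\lesssim\sqrt{nR}$.

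\subsection*{Case II: proof of Lemma \ref{cone}(b)}

Now $P=\pm(\xi_1^k,\dots,\xi_d^k)$ with $k$ even. For an integer $L$ to be chosen, let
\[
\chi_i(\xi)=\chi(2^{-(i+1)L}\xi)-\chi(2^{-iL}\xi).
\]
We claim that for each real $e\ne0$
\begin{equation}\label{block}
\chi_0\tau=a_eP_1+\nu_e\cdot P^\perp,\qquad\|a_e\|_{(1)}\lesssim1,\quad\|\nu_e\exp(2^{-L}\omega)\|_{(1)}\lesssim2^{C_1L},
\end{equation}
with constants independent of $e$ and $L$.

Consider the vectors $v=(1,v_2,\dots,v_d)$ with $C_0^{-1}\le|v_j|\le C_0$, for a large constant $C_0$. If $e$ is parallel to none of the corresponding $P(v)$, then $|P^\perp|\asymp|P|$ on $\operatorname{supp}\tau$, and we take $a_e=0$.

Otherwise $P^\perp$ vanishes exactly on the $2^{d-1}$ lines through the points $(1,\pm v_2,\dots,\pm v_d)$. These lines are uniformly separated, and the differential of $P^\perp$ is uniformly non-degenerate in the transverse directions. On each line $\mathcal L$ the even symbol $\tau/P_1$ has a constant value $c_{\mathcal L}$. Let $\pi_{\mathcal L}$ be the orthogonal projection onto $\mathcal L^\perp$, and put
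\[
a_e(\xi)=\chi_0(\xi)\sum_{\mathcal L}c_{\mathcal L}\,\chi(C_2\pi_{\mathcal L}\xi)
\]
with a large constant $C_2$. The factor $\chi_0$ is a difference of two dilates of $\chi$. Each $\chi(C_2\pi_{\mathcal L}\xi)$ is the Fourier transform of a Schwartz density on $\mathcal L^\perp$. Hence $\|a_e\|_{(1)}\lesssim1$. The function $\chi_0\tau-a_eP_1$ vanishes on all the lines, so Hadamard's lemma divides it by $P^\perp$. The quotient $\nu_e$ is supported in $\{1/2\le|\xi|_\Lambda\le2^L\}$, and its derivatives up to any fixed order are bounded by a power of $2^L$. This proves \eqref{block}.

Let $t=2^{-iL}$ and $s=2^{-(i+1)L}$. For each $x$ we use the rescaled identity \eqref{block} with $e=H_tg(x)$. By \eqref{weight}, since $p_{t-s}\asymp p_t$,
\[
H_{t-s}|(\chi_i\tau)(D)f|(x)\lesssim H_{t-s}|g_1|(x)+2^{C_1L}H_{t-s}|(H_sg)^\perp|(x).
\]
Integrating in $x$ and using \eqref{perp2}, we get
\[
\|(\chi_i\tau)(D)f\|_1\lesssim1+2^{C_1L}\sqrt{R\,(\|H_sg\|_1-\|H_tg\|_1)} .
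\]
There are $O(n/L)$ blocks, and the differences under the root add up to $O(R)$. Thus $\|\tau(D)f\|_1\lesssim n/L+2^{C_1L}R\sqrt n$. We choose $L$ so that $2^{C_1L}\asymp n^{1/4}$. \qed

\begin{proof}[Proof of Corollary \ref{plane}]
Take $\alpha,\alpha'\in\{\alpha_j\}$ on opposite sides of $\beta$, with $\alpha-\beta\in2\mathbb Z^2$ if possible. Let $\gamma$ be their coordinatewise minimum. Theorem \ref{pure} applied to $D^\gamma f$ gives the upper bounds: its case (i) occurs exactly when $\alpha\equiv\alpha'\not\equiv\beta$ modulo $2\mathbb Z^2$.

Write $\alpha_j=\beta+t_jv$ with $v$ a primitive integer vector. If no $\alpha_j-\beta$ lies in $2\mathbb Z^2$, then all $t_j$ are odd. So we are in case (i), and Theorem \ref{lower}(b) gives the lower bound.
\end{proof}

\section*{Proof of Theorem \ref{slow}}

We use the tools above with $\Lambda=(1,1)$. Let $u$ be real, $g=-\nabla^2u$, $\|g\|_1=1$ and $q=\tau(D)u$. Matrices carry the Euclidean norm. Put
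\[
n\asymp\ln N,\qquad L=\lceil4\log_2n\rceil,\qquad J=\lceil n/L\rceil,\qquad t_i=2^{-iL}.
\]
Let $X_{-1}$ be uniform on $\T^2$, and let the steps $X_{i+1}-X_i$ be independent with densities $p_{t_i-t_{i+1}}$. Then $G^i=H_{t_i}g(X_i)$ and $q^i=H_{t_i}q(X_i)$ are martingales for the natural filtration $(\F_i)$, and $\E|G^i|\le1$. By \eqref{trivial}, $\E|q^0|\lesssim1$, and it suffices to prove that $\E|q^J|\lesssim L^5$. Sums over $i$ run over $0\le i<J$.

On symmetric $2\times2$ matrices put $S(G)=\det G/|G|$. Since $\tau$ is even, there is a function $F$, smooth off the origin and positively homogeneous of degree one, with $F(\pm\xi\otimes\xi)=\pm\tau(\xi)$. For any $\Phi$ with this smoothness and homogeneity, Taylor's formula on the unit sphere gives
\begin{equation}\label{taylor}
\Phi(G)=\nabla\Phi(e)\cdot G+O(b(G,e)).
\end{equation}
Moreover $\E b(G^{i+j},G^{i-1})=\E|G^{i+j}|-\E|G^{i-1}|$, so
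\begin{equation}\label{budget}
\sum_i\E\,b(G^{i+j},G^{i-1})\lesssim1\qquad(j=0,1,2).
\end{equation}

Put $w(G)=|S(G)|+|G|/n$, $W_i=\max_{-1\le k\le i}w(G^k)$ and $W=W_{J+1}$. We say that a random sequence $(Y_i)$ has \emph{size} $A$ if $Y_i=Y_i'+Y_i''$, where
\[
\sum_i\E\frac{|Y_i'|^2}{W_{i-1}}\lesssim A^2L,\qquad\sum_i\E|Y_i''|\lesssim A\big(\sqrt{L\,\E W}+L\big).
\]
By the Cauchy--Schwarz inequality, this implies
\begin{equation}\label{square}
\E\Big(\sum_i|Y_i|^2\Big)^{1/2}\lesssim A\big(\sqrt{L\,\E W}+L\big).
\end{equation}

Given $\F_{i-1}$, let $e=G^{i-1}$. Choose orthonormal coordinates in which $e$ is a multiple of $\operatorname{diag}(1,\rho)$ with $|\rho|\le1$. Put $\rho'=\rho$ if $|\rho|\ge1/n$, and $\rho'=1/n$ otherwise. In these coordinates define
\[
h_1(G)=G_{22}-\rho'G_{11},\qquad h_2(G)=\sqrt{|\rho'|}\,G_{12}.
\]

\subsection*{Step 1: the sequences $h_1(G^{i+2})$ and $h_2(G^{i+2})$ have size $1$}

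Write $G=G^{i+2}$. For powers of two $\sigma\in[1/n,1]$ let $\Xi_\sigma(G)=(S(G),\sigma|G|)\in\R^2$, and put
\[
B_i=b(G,e)+\sum_\sigma b\big(\Xi_\sigma(G),\Xi_\sigma(e)\big).
\]
By \eqref{taylor}, the conditional mean of $\Xi_\sigma(G)$ given $\F_{i-1}$ is $\Xi_\sigma(e)+O(\E[b(G,e)\mid\F_{i-1}])$. So the term with index $\sigma$ has expectation
\[
\E|\Xi_\sigma(G^{i+2})|-\E|\Xi_\sigma(G^{i-1})|+O(\E b(G,e)).
\]
Telescoping and \eqref{budget} give $\sum_i\E B_i\lesssim L$.

Take $\sigma\asymp|\rho'|$. Let $r=S(e)/|e|=\rho/(1+\rho^2)$ and $Z=\big|S(G)-r|G|\big|$. The component of $\Xi_\sigma(G)$ orthogonal to $\Xi_\sigma(e)$ has length comparable to $Z$. Also $|\Xi_\sigma(G)|\lesssim w(G)+Z$, because $\sigma\lesssim|r|+1/n$. Hence \eqref{perp} yields
\[
Z\lesssim\sqrt{B_iw(G)}+B_i,\qquad\sigma|G|\lesssim w(G)+B_i .
\]
Using \eqref{perp} once more, we get $\sqrt\sigma\,|G^\perp|\lesssim\sqrt{B_iw(G)}+B_i$. This bounds $h_2(G)$, and it bounds $h_1(G)$ when $|\rho|>1/2$. For $|\rho|\le1/2$ we use instead \eqref{taylor} and a direct calculation of the gradient:
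\[
S(G)-r|G|=\pm\frac{1-\rho^2}{(1+\rho^2)^{3/2}}\,(G_{22}-\rho G_{11})+O(b(G,e)).
\]
In all cases,
\[
|h_1(G)|+|h_2(G)|\lesssim\sqrt{B_iW_{i-1}}+\Big(\sqrt{B_i\,(w(G)-W_{i-1})_+}+B_i+|G|/n\Big).
\]
We split $h_1$ and $h_2$ in proportion to the two terms on the right. Since
\[
\sum_i(w(G^{i+2})-W_{i-1})_+\le\sum_i(W_{i+2}-W_{i-1})\le3W,
\]
both sequences have size $1$. Given $\F_{i-1}$, the parts of this splitting are functions of $X_{i+2}$ alone.

\subsection*{Step 2: two martingales of size $L^2$}

We claim that the martingale differences
\[
Y_i=\nabla S(G^{i-1})\cdot(G^{i+1}-G^i),\qquad
\tilde Y_i=q^{i+1}-q^i-\nabla F(G^{i-1})\cdot(G^{i+1}-G^i)
\]
have size $L^2$. Each of them equals $H_{t_{i+1}}v(X_{i+1})-H_{t_i}v(X_i)$, where $v=\Theta(D)u$ and
\[
\Theta(\xi)=\nabla S(e)\cdot(\xi\otimes\xi)\quad\text{or}\quad\Theta(\xi)=\tau(\xi)-\nabla F(e)\cdot(\xi\otimes\xi).
\]

\emph{Frequency localization.} Let $\chi_i(\xi)=\chi(2^{-L/2}t_{i+1}\xi)-\chi(2^{L/2}t_i\xi)$ and $\varphi=\chi_i(D)H_{t_{i+1}}v$. The difference in question equals
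\begin{equation}\label{local}
\varphi(X_{i+1})-\E[\varphi(X_{i+1})\mid\F_i]
\end{equation}
up to an error whose absolute value has expectation $O(2^{-L/4})=O(1/n)$. The coefficients of $v$ are bounded and $\F_{i-1}$-measurable, so it suffices to check this for $q$ and for the entries of $g$. Their dyadic pieces have norm $O(1)$. The discarded high frequencies are damped exponentially by $H_{t_{i+1}}$. A discarded low piece at frequency $2^k$ changes by $O((2^k|z|)^{1/2})$ in $L_1$ under translation by $z$. Since $\int|z|^{1/2}p_{t_i}(z)\,dz\lesssim t_i^{1/2}$, the low pieces contribute $O(2^{-L/4})$.

\emph{Division.} If $\rho=0$, then $\Theta=O(\xi_2^2)$. This is a direct calculation for $S$, and for $F$ it follows from \eqref{taylor} at $G=\pm\xi\otimes\xi$. For general $\rho$ we therefore have $\Theta=\mu\xi_2^2+\rho\kappa$, with a symbol $\mu$ and a quadratic form $\kappa$ with bounded coefficients.

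In the variables $\xi'=(\sqrt{|\rho'|}\,\xi_1,\xi_2)$, both $\xi_2^2$ and $\rho\kappa$ are quadratic forms with bounded coefficients. In the same variables
\[
h_1(\xi\otimes\xi)=\xi_2'^{\,2}\mp\xi_1'^{\,2},\qquad h_2(\xi\otimes\xi)=\xi_1'\xi_2',
\]
and these have no common zero except the origin. Hence $\Theta$ is a sum of at most four terms $\mu(\xi)\nu(\xi')h_j(\xi\otimes\xi)$ with symbols $\mu,\nu$. Accordingly, $\varphi$ is a sum of terms $\check a*h_j(H_{t_{i+2}}g)$, where
\[
a=\big(\mu\chi_i\exp(-(t_{i+1}-t_{i+2})\omega)\big)\cdot\nu(\xi').
\]

The first factor has $\|\cdot\|_{(t_{i-1})}\lesssim L$. On its support $|\xi'|$ meets $O(L)$ dyadic shells, and
\[
|\xi'|\gtrsim n^{-1/2}2^{-L/2}/t_i\ge1/t_{i-1}.
\]
Cut $\nu$ off to these shells. Its norm in the primed variables is then $O(L)$. Returning to the original variables only contracts the kernel. So $\|a\|_{(t_{i-1})}\lesssim L^2$.

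\emph{Averaging.} Given $\F_{i-1}$, both $X_{i+1}-X_{i-1}$ and $X_{i+2}-X_{i-1}$ have densities comparable to $p_{t_{i-1}}$. By \eqref{weight} and the Cauchy--Schwarz inequality, for any $h$ and $k=1,2$,
\[
\E\big[|\check a*h|^k(X_{i+1})\mid\F_{i-1}\big]\lesssim L^{2k}\,\E\big[|h|^k(X_{i+2})\mid\F_{i-1}\big].
\]
Applying this to the two parts from Step 1, we see that $\varphi(X_{i+1})$ has size $L^2$. Conditioning on $\F_i$ preserves both bounds, so \eqref{local} has size $L^2$ as well. This proves the claim.

\subsection*{Step 3: conclusion}

By \eqref{taylor} and \eqref{budget}, for $\Phi\in\{S,F\}$ and $0\le k\le J$,
\[
\Phi(G^k)=\Phi(G^0)+\sum_{i<k}\nabla\Phi(G^{i-1})\cdot(G^{i+1}-G^i)+O(V),
\]
where $V\ge0$ does not depend on $k$ and $\E V\lesssim1$. Davis's inequality \cite{D} states that for martingale differences $\E\max_k|\sum_{i<k}Y_i|\lesssim\E(\sum Y_i^2)^{1/2}$.

Take $\Phi=S$. The indices $-1$ and $J+1$ and the terms $|G^k|/n$ contribute $O(1)$ to $\E W$. So \eqref{square} gives
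\[
\E W\lesssim L^2\big(\sqrt{L\,\E W}+L\big).
\]
Since $\E W$ is finite, $\E W\lesssim L^5$. Taking $\Phi=F$, we conclude that
\[
\E|q^J|\lesssim1+\E\Big|\sum_i\tilde Y_i\Big|\lesssim L^2\big(\sqrt{L\,\E W}+L\big)\lesssim L^5 .
\]
As $L\asymp\ln\ln N$, the theorem follows. \qed

\section*{Proof of Theorem \ref{qual}}

We use the quasiconvex envelope from \cite{KK,KSW} and a blow-up argument in the style of \cite{KK}. The new point is to treat the monomials one at a time, in an order that makes parity irrelevant.

The inequality on $\R^d$ implies the one on $\T^d$: apply it to $\chi(x/R)f(x)$ and let $R\to\infty$. By density it then holds for all smooth periodic $f$. Let $\mathcal A=\{\alpha:\langle\alpha,\Lambda\rangle=\ell\}$, let $V=\mathbb C^{\mathcal A}$ with standard basis $(e_\alpha)$, and write $\nabla f=(D^\alpha f)_{\alpha\in\mathcal A}$. Regard $Q$ and the $P_j$ as functionals on $V$, and put
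\[
F(v)=C\sum_j|P_jv|-|Qv|,\qquad B(v)=\inf_{f\in C^\infty(\T^d)}\int F(v+\nabla f).
\]
Call a function $G\colon V\to\R$ \emph{admissible} if it is Lipschitz, positively homogeneous of degree one, and satisfies $G(v)\le\int G(v+\nabla\varphi)$ for all $v$ and all smooth $\varphi$.

By assumption $B(0)=0$. Thus $B$ is finite, Lipschitz and homogeneous, and $B\le F$. It is also admissible. To see this, divide the torus into small boxes $\Omega_a$, pick $x_a\in\Omega_a$, and choose $f_a$ nearly optimal for $B(v+\nabla\varphi(x_a))$. Test $B(v)$ with
\[
\varphi(x)+R^{-\ell}\sum_a\chi_a(x)f_a(\delta_Rx),\qquad\chi_a\in C_0^\infty(\Omega_a),\quad0\le\chi_a\le1,\quad R\in\N .
\]
Let $R\to\infty$, then let $\chi_a\to\mathbf 1_{\Omega_a}$, and finally shrink the boxes.

We show that every admissible function dominates a real linear functional. Choose $\Gamma\in\N^d$ such that the numbers $\langle\alpha,\Gamma\rangle$, $\alpha\in\mathcal A$, are distinct. List the real basis $\{e_\alpha,ie_\alpha\}$ as $v_1,v_2,\dots$ in order of decreasing $\langle\alpha,\Gamma\rangle$. Suppose that $G$ is admissible and that $G(v+u)=G(v)+G(u)$ for all $v\in V$ and all $u$ in $U=\operatorname{span}_\R(v_1,\dots,v_{r-1})$. In particular, $G$ is linear on $U$.

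Write $v_r=ce_\alpha$. For $a\in\R$ and $R\in\N$ test admissibility with
\[
\varphi(x)=ac\,R^{-\langle\alpha,\Gamma\rangle}h\Big(\sum_jR^{\gamma_j}x_j\Big),
\]
where $h$ is the shift of the cosine with $h^{(|\alpha|)}=\cos$. The components of $\nabla\varphi$ with larger $\langle\cdot,\Gamma\rangle$ lie in $U$ and have mean zero, so they do not affect $\int G(v+\nabla\varphi)$. The components with smaller $\langle\cdot,\Gamma\rangle$ tend to zero as $R\to\infty$. Therefore
\[
G(v)\le\frac1{2\pi}\int_0^{2\pi}G(v+a\cos t\;v_r)\,dt\qquad\text{for all }v\text{ and }a .
\]
Mollifying and letting $a\to0$ shows that $G$ is convex in the direction $v_r$.

The function $t\mapsto G(v+tv_r)-tG(v_r)$ is thus convex and bounded on $[0,\infty)$. Hence it decreases to a limit $G'(v)\le G(v)$. The function $G'$ is admissible, by dominated convergence. It satisfies
\[
G'(v+u+sv_r)=G'(v)+G(u)+sG(v_r)\qquad(u\in U,\ s\in\R),
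\]
so the induction continues with $G'$. It ends with a linear functional.

Starting from $G=B$, we find a linear functional below $F$. Since $F$ is even, $F\ge0$. Thus $Q$ vanishes on $\bigcap_j\ker P_j$, which means that $Q\in\operatorname{span}\{P_j\}$. \qed

\begin{Rem}
Theorem \ref{pure} gives the exponent of $\ln N$ in every case, but powers of $\ln\ln N$ remain undetermined when $\phi=1/2$ and in some anisotropic cases. We do not know the true order in Theorem \ref{slow}, nor a formula for the order of $K_N$ for an arbitrary set of multi-indices.
\end{Rem}

\end{document}
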